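\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{property}{Property}
\newenvironment{proof}{\paragraph{Proof}}{\hfill$\Box$\bigskip}

\begin{document}

\title{An almost everywhere Cauchy--Lipschitz theorem\\ in any dimension above half a derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a force in $L^\infty_tW^{s,p}_x$ with $s>\max\{1/2,d/p\}$, we prove that Newton's equations in $\RR^d$ have exactly one classical solution for almost every initial datum. No selection principle is used, and the threshold is sharp. The same theorem gives almost everywhere uniqueness for the geodesics of $C^{1,\alpha}$ metrics, and for the trajectories of any incompressible $C^\alpha$ vector field after the addition of almost any constant, as soon as $\alpha>1/2$.
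\end{abstract}

\section{Introduction}

We consider the Cauchy problem for Newton's equations
\begin{equation}\label{newton}
\begin{cases}
\dot X_t=V_t, & X_0=x,\\
\dot V_t=F(t,X_t),\quad & V_0=v,
\end{cases}
\end{equation}
where $x,v\in\RR^d$, $t\in[0,T]$, and the force $F$ is bounded and continuous in $x$. Solutions always exist. The example $F(x)=|x|^\alpha$ near the origin shows that no H\"older condition makes them unique for every datum. The usual remedy is to look for a flow that preserves the Lebesgue measure. This selects one trajectory for almost every datum, but it does not say that the equation determines the motion. We ask for the stronger

\begin{property}\label{P}
For almost every $(x,v)\in\RR^{2d}$, the Cauchy problem has exactly one absolutely continuous solution on $[0,T]$.
\end{property}

We find the regularity at which it starts to hold. As usual $W^{s,\infty}=C^s$.

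\begin{thm}\label{main}
Let $d\ge1$, $0<s<1$ and $1\le p\le\infty$.
\begin{itemize}
\item[(i)] If $s>\max\{1/2,d/p\}$, then \eqref{newton} has Property~\ref{P} for every bounded $F\in L^\infty([0,T];W^{s,p}_{loc}(\RR^d))$.
\item[(ii)] If $s<\max\{1/2,d/p\}$, then Property~\ref{P} fails for some continuous, compactly supported $F\in L^\infty([0,T];W^{s,p}(\RR^d))$.
\end{itemize}
\end{thm}

Part (i) is a special case of a result for the system
\begin{equation}\label{system}
\dot Z_t=\Phi(t,Z_t),\quad Z_0=z,\qquad \Phi(t,x,v)=\big(v+b(t,x),\ \Sigma(v)f(t,x)\big).
\end{equation}
Here $Z=(X,V)$, $z=(x,v)$, the fields $b$ and $f$ take values in $\RR^d$ and $\RR^{d'}$, and $\Sigma$ is a bounded $C^1$ matrix with bounded derivative. The result says that the conclusion of Gronwall's lemma holds at almost every point.

\begin{thm}\label{general}
Let $\max\{1/2,d/p\}<s<1$. Assume that $b,f$ are bounded and belong to $L^\infty([0,T];W^{s,p}_{loc})$, and that $\dv b$ is bounded from below. Then for almost every $z$ there are a solution $Z$ of \eqref{system} and a constant $C(z)$ such that every continuous curve $\tilde Z:[0,T]\to\RR^{2d}$ satisfies
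\begin{equation}\label{gronwall}
\sup_{[0,T]}|\tilde Z-Z|\le C(z)\Big(\sup_{[0,T]}|e|+\mathrm{Var}\,e^1\Big),
\end{equation}
where $e_t=(e^1_t,e^2_t)=\tilde Z_t-z-\int_0^t\Phi(t',\tilde Z_{t'})\,dt'$. In particular $Z$ is the only solution. Without the assumption on $\dv b$, the same holds on an interval $[0,T(z)]$ with $T(z)>0$.
\end{thm}

Thus the trajectory is stable, at a linear rate, under arbitrary perturbations of the datum or of the force, and under any continuous noise added to the velocity. By Stepanov's theorem, every selection of solutions $z\mapsto Z_t(z)$ is differentiable almost everywhere. Two other choices of $\Phi$ give

\begin{cor}\label{cor}
Let $\alpha>1/2$.
\begin{itemize}
\item[(a)] Let $b\in L^\infty([0,T];C^\alpha(\RR^d))$ have divergence bounded from below. For almost every constant $v\in\RR^d$, the equation $\dot X=b(t,X)+v$ has exactly one solution from almost every initial point.
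\item[(b)] On a smooth manifold of any dimension with a Riemannian or Lorentzian metric of class $C^{1,\alpha}_{loc}$, almost every tangent vector is the initial velocity of exactly one maximal geodesic.
\end{itemize}
\end{cor}

Flows with bounded compression were introduced by DiPerna and Lions \cite{DL} for Sobolev fields. The theory was extended to $BV$ forces by Bouchut \cite{Bo} and to general $BV$ fields by Ambrosio \cite{Am}, and made quantitative by Crippa and De Lellis \cite{CD}. Champagnat and Jabin \cite{CJ} went below one derivative for \eqref{newton} in any dimension, with an autonomous force in $H^{3/4}\cap L^\infty$; see also \cite{JM} for electromagnetic fields. They showed that their quantitative estimate requires half a derivative. They left open both the optimal exponent and the uniqueness among all solutions, and these two questions are our starting point. Their hypothesis and ours do not contain each other when $d\ge2$. Part (ii) shows that in these dimensions $H^{3/4}$ does not give Property~\ref{P}, at least for time dependent forces.

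For general vector fields, almost everywhere uniqueness among all solutions is known in $W^{1,p}$ with $p>d$, by Caravenna and Crippa \cite{CC}. Bru\`e, Colombo and De Lellis \cite{BCD} proved that it fails for $p<d$ although the flow is unique; see also \cite{PS,Ku}. Geodesics of $C^{1,\alpha}$ metrics may branch for every $\alpha<1$, by examples of Hartman and Wintner \cite{HW}.

Classical uniqueness for H\"older fields can be restored by randomness or by an irregular perturbation. One may add a Brownian path, as Davie did \cite{Da}, or another very rough path \cite{CG,GG}. The work closest to Corollary~\ref{cor}(a) is by Colombo, Hess-Childs and Rowan \cite{CHR}. They treat autonomous fields whose scales are independent random fields of finite range, and they obtain a Lipschitz flow away from the zeros of the field for $\alpha>1/2$, with counterexamples below $1/2$. Our conclusion holds only almost everywhere, but the field is arbitrary and the perturbing path is a straight line.

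We do not treat the endpoint $s=\max\{1/2,d/p\}$. The examples in Theorem~\ref{main}(ii) depend on time, and we make no claim of optimality within autonomous forces.

As in \cite{CJ}, the gain of regularity comes from integrating the force along trajectories. The difficulty is that a second solution may be chosen freely for each datum. The positions of these competitors can be concentrated on a null set, so Liouville's theorem says nothing about them. We therefore prove a maximal estimate over \emph{all} curves near a trajectory. For $g$ of size $1$ and wavelength $\delta\ll r$, it has the form
\[
\int\sup_{\|\xi\|\le r}\Big|\int_0^1 g\big(t,X_t(z)+\xi_t\big)\,dt\Big|\,dz\le C\,r\,\delta^{-1/2-\eps},
\]
where $\|\xi\|$ is a variation norm. The factor $r$ acts as a Lipschitz bound, and $\delta^{-1/2}$ is the half derivative.

This is a problem of Kakeya type for thin tubes that are evenly distributed at a coarser scale. For straight tubes in dimensions $2$ and $3$, Guth, Solomon and Wang \cite{GSW} proved sharp incidence bounds by induction on scales; see also \cite{Br}. We need a bound of that kind for rough curves in any dimension. We obtain it by iterating a two-time count, in the spirit of Bourgain's bush argument \cite{Bou} and Wolff's two-ends reduction \cite{Wo}. It is then combined with a version of the averaging lemma of \cite{GLPS}. To return to the differential equation we use nonlinear Young integrals, as in \cite{CG,CHR}.

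\medskip
Section~\ref{prelim} states the key estimate and derives the uniqueness results from it. Section~\ref{example} constructs the examples. Section~\ref{control} proves the estimate.

\paragraph{Notation}
\begin{itemize}
\item $B_R$ is the closed ball of radius $R$ centered at $0$, and $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$.
\item A number is dyadic if it belongs to $2^{\ZZ}$.
\item A $(\delta,w)$-box is the product of two half-open cubes of $\RR^d$, parallel to the axes, of sides $\delta$ and $w$. It is a grid box if its corners lie in $\delta\ZZ^d\times w\ZZ^d$.
\item $[G]_{q;I}=\sup\big(\sum_i|G_{t_{i+1}}-G_{t_i}|^q\big)^{1/q}$, the supremum being over the partitions of the interval $I$. We omit $I$ when $I=[0,1]$. If $G$ is continuous and $[G]_q<\infty$, then $I\mapsto[G]_{q;I}^q$ is continuous and superadditive.
\item $C$ stands for constants whose value may vary.
\end{itemize}

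\section{Preliminary results}\label{prelim}

\subsection{Reduction of the problem}\label{reduc}

From now on $F=(b,f)$. It is enough to consider data in a bounded set. Since $F$ and $\Sigma$ are bounded, \eqref{gronwall} is obvious if $\sup|e|\ge1$, and all other curves stay in a fixed set $B_R\times B_R$. So we may multiply $F$ by a nonnegative cut-off in $x$. This keeps $\dv b$ bounded from below.

Because $s>\max\{1/2,d/p\}$, we have $W^{s,p}_{loc}\subset W^{s',2d}_{loc}$ for some $s'\in(1/2,1)$, which we rename $s$. Fix an even real Schwartz function $\varphi$ with $\hat\varphi=1$ on $B_1$ and $\hat\varphi=0$ outside $B_2$. Put
\[
\delta_n=16^{-n},\qquad F^n=(b^n,f^n)=\varphi_{\delta_n}*_xF,\qquad F_n=F^n-F^{n-1}.
\]
As $F$ has compact support, we have, uniformly in $t$,
\begin{equation}\label{besov}
\|F_n\|_{L^2_x}+\|F_n\|_{L^{2d}_x}\le C\delta_n^s,\qquad \|F\|_{C^{s-1/2}_x}\le C.
\end{equation}
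We fix
\[
\kappa=\frac{s-1/2}{d+4},\qquad q=\frac2{1+\kappa}\in(1,2).
\]
For curves on $[0,1]$ and a datum $z$ we write
\begin{gather*}
\|(\xi,\upsilon)\|=\sup|\xi|+[\xi]_q+\sup|\upsilon|,\\
\mathcal D_F(\tilde Z)=\Big\|\tilde Z-z-\int_0^\cdot\Phi(t,\tilde Z_t)\,dt\Big\|.
\end{gather*}
Theorem~\ref{general} will follow by scaling from a statement on the unit time interval.

\begin{prop}\label{local}
There is $c_0=c_0(d,s,\Sigma)>0$ with the following property. Let $\Omega\subset\RR^d\times B_R$ have finite measure. Let $F$ be bounded and uniformly continuous in $x$, uniformly in $t$. Assume that $\|f\|_\infty+\|\nabla F^0\|_\infty\le c_0$ and that
\begin{equation}\label{beta}
\|F_n\|_{L^\rho([0,1]\times\RR^d)}\le\beta\,|\Omega|^{1/\rho}\,\delta_n^s\qquad(n\ge1,\ \rho=2,\,2d).
\end{equation}
Then for all $z\in\Omega$ outside a set of measure $C\beta^2|\Omega|$, there is a solution $Z$ on $[0,1]$ such that $\|\tilde Z-Z\|\le C\,\mathcal D_F(\tilde Z)$ for every continuous $\tilde Z$. The constant $C$ depends only on $d,s,\Sigma,R$ and an upper bound for $\|b\|_\infty$.
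\end{prop}

\subsection{The key estimate}

Let $(\Omega,m)$ be a finite measure space, whose points we call labels. Let $(Y,V):[0,1]\times\Omega\to\RR^{2d}$ be measurable, and continuous in time. Given $0<r\le1\le M$, we say that this family of curves is \emph{$(r,M)$-regular} if the following two conditions hold.
\begin{itemize}
\item[(H1)] $|V|\le M$, and $m\{z:(Y_t,V_t)(z)\in Q\}\le M|Q|$ for every $t$ and every $(r,r)$-box $Q$.
\item[(H2)] There are numbers $\omega_z(I)\ge0$, measurable in $z$, such that $I\mapsto\omega_z(I)^2$ is superadditive on intervals, $\omega_z([0,1])^2\le M$, and the following is true. Take two labels and put $y=Y(z')-Y(z)$, $u=V(z')-V(z)$. If $t_0,t\in I$, $|y_{t_0}|\le r$ and $|I|\,|u_{t_0}|\le r$, then
\[
|u_t-u_{t_0}|\le r,\qquad |y_t-y_{t_0}-(t-t_0)u_{t_0}|\le r\big(\omega_z(I)+\omega_{z'}(I)\big).
\]
\end{itemize}
So the curves are spread out at scale $r$, and two of them move almost freely relative to each other while they are close. Nothing is assumed about their distribution below scale $r$.

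\begin{prop}\label{key}
Consider an $(r,M)$-regular family, a dyadic $\delta\le r^{1+\kappa}$, and a real function $g(t,x)$ whose Fourier transform in $x$ is supported in $\{1/16\le\delta|k|\le2\}$. Put $G_t(z)=\int_0^tg(t',Y_{t'}(z))\,dt'$ and
\[
\|g\|_m=\sum_{\rho\in\{2,2d\}}m(\Omega)^{1-1/\rho}\,\|g\|_{L^\rho([0,1]\times\RR^d)}.
\]
For every $\eps>0$ there is $C=C(d,M,\kappa,\eps)$ such that
\[
\int_\Omega[G]_1\,dm\le C\delta^{-1/2}\|g\|_m,\qquad \int_\Omega[G]_2\,dm\le C\,r\,\delta^{-1/2-\eps}\|g\|_m.
\]
\end{prop}

Since $[G]_q\le[G]_1^\kappa[G]_2^{1-\kappa}$ and $\delta\le r$, the choice $\eps=\kappa$ gives
\begin{equation}\label{keyq}
\int_\Omega[G]_q\,dm\le C\,r\,\delta^{-1/2-2\kappa}\|g\|_m.
\end{equation}

\subsection{From Prop.~\ref{key} to Prop.~\ref{local}}

For a curve $X$, let $\langle g,X\rangle_{\rho;I}$ be the $q$-variation on $I$ of the path
\[
t\longmapsto\int_0^tg(t',X_{t'}+\cdot)\,dt'\ \in C(B_\rho).
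\]
For $\rho=0$ this is the $q$-variation of the integral of $g$ along $X$. We use Young's inequality \cite{Yo} in its nonlinear form, for which see also \cite{CG}.

\begin{lem}\label{young}
Let $g$ be bounded and $C^1$ in $x$, with bounded gradient. If $X,\zeta$ are continuous and $|\zeta|\le\rho$ on $I$, then
\[
\Big[\int^\cdot\big(g(t,X_t+\zeta_t)-g(t,X_t)\big)dt\Big]_{q;I}\le C\,\langle\nabla g,X\rangle_{\rho;I}\Big(\sup_I|\zeta|+[\zeta]_{q;I}\Big).
\]
\end{lem}

\begin{proof}
Write $\lambda_{ac}=\langle\nabla g,X\rangle_{\rho;[a,c]}$ and $\Xi_{ac}=\int_a^c(g(t,X_t+\zeta_a)-g(t,X_t))\,dt$. For $a<a'<c$ in $I$,
\[
|\Xi_{ac}|\le\lambda_{ac}|\zeta_a|,\qquad|\Xi_{ac}-\Xi_{aa'}-\Xi_{a'c}|\le\lambda_{a'c}|\zeta_{a'}-\zeta_a|.
\]
Take a partition of $[a,c]$ with $N$ interior points. By the arithmetic--geometric mean inequality, one of them can be removed while changing the sum of the $\Xi$'s by at most $N^{-2/q}\lambda_{ac}[\zeta]_{q;I}$. This is summable in $N$. As the mesh tends to zero, the sums converge to the integral over $[a,c]$, which is therefore at most $C\lambda_{ac}(\sup_I|\zeta|+[\zeta]_{q;I})$. We conclude by the superadditivity of $\lambda^q$.
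\end{proof}

Let $Z^n=(X^n,V^n)$ be the flow of \eqref{system} with $F^n$ in place of $F$. Put $r_n=\delta_n^{1-\kappa}$, so that $8\le r_n/r_{n+1}\le16$, and
\[
\mathcal X_n(z)=\{X^n(z)+\xi:\ \xi\text{ continuous},\ \sup|\xi|+[\xi]_q\le r_n\}.
\]
Set $\Omega_0=\Omega$. Let $\Omega_{n+1}$ be the set of $z\in\Omega_n$ such that
\begin{equation}\label{good}
\sup_{Y\in\mathcal X_n(z)}\langle\nabla F_{n+1},Y\rangle_{r_n}+\frac1{r_n}\sum_{j>n}\ \sup_{Y\in\mathcal X_n(z)}\langle F_j,Y\rangle_0\le c_0\,\delta_n^{\kappa/2}.
\end{equation}
Each bracket is continuous in $\xi$ for the uniform norm. Hence the suprema may be taken over a fixed countable set of $\xi$'s, and they are measurable.

In the first two steps the constants do not depend on $c_0\le1$. The matrix $\Sigma(V^n_t)$ is bounded and Lipschitz in $t$, uniformly in $n$. Integrating by parts, we get for any integrable $h$
\begin{equation}\label{ipp}
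\Big|\int_a^c\Sigma(V^n_t)h_t\,dt\Big|\le C\sup_{a\le t\le c}\Big|\int_a^th\Big|.
\end{equation}

\paragraph{Step 1: stability on the good sets.}
We show by induction that $\mathcal X_n(z)\subset\dots\subset\mathcal X_0(z)$ for $z\in\Omega_n$. If this holds at rank $n$, then \eqref{good} at the previous ranks applies to $Y=X^n(z)$. Summing, we find
\begin{equation}\label{grad}
\langle\nabla F^n,X^n(z)\rangle_{8r_n}\le Cc_0\qquad(z\in\Omega_n).
\end{equation}
Let $z\in\Omega_{n+1}$, and let $H$ be either $F$ or $F^{n+1}$. Take $\tilde Z=(Y,W)$ with $\mathcal D=\mathcal D_H(\tilde Z)\le r_n/8$. Write $(\xi,\upsilon)=\tilde Z-Z^n(z)$, and let $N(t)$ be the norm of this curve stopped at time $t$. The function $N$ is continuous and $N(0)\le\mathcal D$.

Suppose that $N(t)\le r_n$. On $[0,t]$ we split
\[
H(Y)-F^n(X^n)=(H-F^n)(Y)+\big(F^n(Y)-F^n(X^n)\big).
\]
The primitive of the first term has $q$-variation at most $c_0r_n$, by \eqref{good} applied with the stopped $\xi$. That of the second has $q$-variation at most $Cc_0r_n$, by Lemma~\ref{young} and \eqref{grad}. Replacing $\Sigma(W)$ by $\Sigma(V^n)$ in the velocity equation costs $Cc_0r_n$. Using \eqref{ipp}, we obtain on $[0,t]$
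\[
\sup|\upsilon|\le\mathcal D+Cc_0r_n,\qquad\sup|\xi|+[\xi]_{q;[0,t]}\le\mathcal D+2\sup|\upsilon|+Cc_0r_n.
\]
For $c_0$ small, this gives $N(t)\le4\mathcal D+r_n/4<r_n$. By continuity,
\begin{equation}\label{trap}
\mathcal D_H(\tilde Z)\le r_n/8\quad\Longrightarrow\quad\|\tilde Z-Z^n\|\le4\mathcal D_H(\tilde Z)+r_n/4.
\end{equation}
In particular $\|Z^{n+1}-Z^n\|\le r_n/4$. So $\mathcal X_{n+1}\subset\mathcal X_n$, which closes the induction.

Now let $z\in\bigcap_n\Omega_n$. Then $Z^n$ converges to a curve $Z$ with $\|Z-Z^n\|\le r_n/2$, and $Z$ is a solution because $F^n\to F$ uniformly. By \eqref{trap}, $\|\tilde Z-Z\|\le2r_n$ for every $n$ with $r_n\ge8\mathcal D_F(\tilde Z)$. Hence $\|\tilde Z-Z\|\le256\,\mathcal D_F(\tilde Z)$ if $\mathcal D_F(\tilde Z)\le1/8$. Otherwise the trivial bound $\|\tilde Z-Z\|\le4\mathcal D_F(\tilde Z)+C\|F\|_\infty$ is enough.

\paragraph{Step 2: competitors form a regular family.}
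Choose measurably $Y(z)=X^n(z)+\xi(z)\in\mathcal X_n(z)$, and put $r=r_n$. We claim that $(Y,V^n)$ is $(r,M)$-regular on any measurable subset of $\Omega_n$ with the Lebesgue measure, where $M$ does not depend on $n$ or on the choice.

The Jacobian of $Z^n_t$ is the exponential of the integral of $\dv b^n+\dv_v(\Sigma f^n)$ along the trajectory. By \eqref{grad} it is at least $e^{-Cc_0}$ on $\Omega_n$. Since $|\xi|\le r$, (H1) follows.

For (H2), let $\zeta=X^n(z')-X^n(z)$ and $\tilde\zeta_t=\zeta_t-\zeta_{t_0}-(t-t_0)u_{t_0}$. We have $|\zeta_{t_0}|\le3r$ and $|I||u_{t_0}|\le r$. Let $I'$ be the interval between $t_0$ and $t$, and suppose that
\begin{equation}\label{boot}
\sup_{I'}|u-u_{t_0}|+[\tilde\zeta]_{q;I'}\le r.
\end{equation}
Then $|\zeta|\le5r$ on $I'$, $[\zeta]_{q;I'}\le2r$ and $\int_{I'}|u|\le2r$. Put
\[
\lambda_z(I)=\langle\nabla F^n,X^n(z)\rangle_{8r;I}\le Cc_0.
\]
By Lemma~\ref{young}, the primitive of $F^n(X^n(z'))-F^n(X^n(z))$ has $q$-variation at most $Cr\lambda_z(I)$ on $I'$. The two equations of the system and \eqref{ipp} then give
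\[
\sup_{I'}|u-u_{t_0}|\le Cc_0r,\qquad[\tilde\zeta]_{q;I'}\le Cc_0r|I|+Cr\lambda_z(I).
\]
For $c_0$ small this improves \eqref{boot} by a factor $2$. By continuity these bounds hold for all $t\in I$. So (H2) holds with
\[
\omega_z(I)^2=C\big(|I|^2+\lambda_z(I)^2+r^{-2}[\xi(z)]_{q;I}^2\big),
\]
which is superadditive because $q\le2$. We now fix $c_0$.

\paragraph{Step 3: the bad sets are small.}
Let $m$ be the Lebesgue measure on $\Omega'=\Omega_n\setminus\Omega_{n+1}$. Let $j>n$, so that $\delta_j\le r_n^{1+\kappa}$, and let $g$ have spectrum in $\{1/16\le\delta_j|k|\le2\}$. Choose $Y(z)$ attaining at least half of the supremum below. By Step 2 and \eqref{keyq},
\begin{equation}\label{maximal}
\int_{\Omega'}\sup_{Y\in\mathcal X_n(z)}\langle g,Y\rangle_0\,dz\le Cr_n\delta_j^{-1/2-2\kappa}\|g\|_m.
\end{equation}
Since $g=\varphi_{\delta_j/2}*g$, Minkowski's inequality gives
\[
\langle g,Y\rangle_{r_n}\le\int\langle g(\cdot,\cdot+y),Y\rangle_0\ \sup_{|y'|\le r_n}|\varphi_{\delta_j/2}(y'-y)|\,dy.
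\]
So \eqref{maximal} also holds for $\langle g,Y\rangle_{r_n}$, with an extra factor $C(r_n/\delta_j)^d$. By \eqref{beta} and Bernstein's inequality,
\[
\|F_j\|_m+\delta_j\|\nabla F_j\|_m\le C\beta\,\delta_j^s\,|\Omega'|^{1/2}|\Omega|^{1/2}.
\]
On $\Omega'$ the inequality \eqref{good} fails. Integrating it there, we find
\[
c_0\delta_n^{\kappa/2}|\Omega'|\le C\beta\,\delta_n^{s-1/2-(d+3)\kappa}|\Omega'|^{1/2}|\Omega|^{1/2}.
\]
The exponent on the right equals $\kappa$, so $|\Omega'|\le C\beta^2\delta_n^\kappa|\Omega|$. Summing over $n$ proves Prop.~\ref{local}.

\subsection{From Prop.~\ref{local} to Th.~\ref{general} and Cor.~\ref{cor}}

\begin{lem}\label{compress}
Let $F$ be bounded and uniformly continuous in $x$, with $\dv b$ bounded from below. Let $S$ be a measurable set of data whose solution is unique on $[0,t]$. Then $Z_t$ maps the Lebesgue measure on $S$ to a measure with density at most $C$, where $C$ does not depend on $S$ or on $t\le T$.
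\end{lem}

\begin{proof}
Mollify $F$ with a nonnegative kernel. The resulting flows have Jacobians bounded from below, uniformly. They converge to $Z$ at each point of $S$, by the Arzel\`a--Ascoli theorem and uniqueness. The bound on the image measures passes to the limit.
\end{proof}

Take $F$ as in Section~\ref{reduc} and extend it by $0$ for $t>T$. Let $\tau$ be a small power of $16$ and $t_i=i\tau$. The curve $(\tau^{-1}X,V)(t_i+\tau t)$ solves \eqref{system} on $[0,1]$ with the coefficients
\[
\tilde F(t,x)=(b,\ \tau f)(t_i+\tau t,\ \tau x).
\]
By \eqref{besov}, $\|\tilde f\|_\infty+\|\nabla\tilde F^0\|_\infty\le C\tau^{s-1/2}\le c_0$, and \eqref{beta} holds for $\Omega=B_{R/\tau}\times B_R$ with $\beta=C\tau^s$. We apply Prop.~\ref{local} and scale back. This gives a set $N_i$ with $|N_i|\le C\tau^{2s}$ such that uniqueness and \eqref{gronwall} hold on $[t_i,t_{i+1}]$ from every point of $(B_R\times B_R)\setminus N_i$.

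Discard successively the data whose trajectory is in $N_i$ at time $t_i$. Those which remain before stage $i$ have a unique solution on $[0,t_i]$. So by Lemma~\ref{compress} this stage removes a measure at most $C\tau^{2s}$. The total loss is at most $C\tau^{2s-1}$, which tends to $0$ with $\tau$. For the remaining data, \eqref{gronwall} follows by chaining finitely many estimates. If $\dv b$ is arbitrary, we use the first interval only. This proves Theorem~\ref{general}.

Theorem~\ref{main}(i) is the case $b=0$, $\Sigma=\mathrm{Id}$. Corollary~\ref{cor}(a) is the case $f=0$, together with Fubini's theorem.

For Corollary~\ref{cor}(b), the geodesic equation in a chart has the form \eqref{system} after a cut-off in $x$ and $v$, with $b=0$ and $f$ given by the Christoffel symbols. Countably many such systems cover the tangent bundle. Each has a null exceptional set, and by Lemma~\ref{compress} the preimages of null sets under its flow are null. Remove the preimages of the exceptional sets under all finite compositions of changes of chart and of these flows at rational times. A compact piece of geodesic issued from a remaining vector is covered by finitely many rational time steps, and uniqueness holds on each of them. Negative times are handled by reversing the velocity.

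\section{Optimality of the exponents: an example}\label{example}

We prove Theorem~\ref{main}(ii). We construct solutions that start at rest from a Cantor set and fill a set of positive measure in phase space at a time $T$. The idea of spreading a Cantor set one generation at a time was used by Kumar \cite{Ku} for first order equations. Here particles with different velocities cross in space, and the force has to be switched off when they do.

Fix an integer $N\ge3$ and a number $\theta\ge8N$. Put $\eta_n=c\,\theta^{-n}$, where $c>0$ is small. Until $c$ is fixed, constants depend only on $N$. Let $y_1=u_1=1$ and
\[
(N_n,\ y_{n+1},\ u_{n+1})=\begin{cases}(2N,\ y_n/(2N),\ u_n)&\text{if $n$ is odd},\\ (N,\ y_n,\ u_n/N)&\text{if $n$ is even}.\end{cases}
\]
Thus $y_n\simeq(2N)^{-n/2}$ and $u_n\simeq N^{-n/2}$. Let $I_1,I_2,\dots$ be consecutive intervals, of length $2y_n/u_n$ for odd $n$ and $y_n/u_n$ for even $n$. They fill a bounded interval $[0,T)$. Other values of $T$ are obtained by rescaling time.

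The one-dimensional trajectories will be
\[
\gamma_\omega=\sum_{n\ge1}\omega_na_n,\qquad\omega_n\in\{0,\dots,N_n-1\}.
\]
Here $a_n$ is a $C^2$ function equal to $\eta_n$ before $I_n$. After $I_n$, it is the constant $y_{n+1}$ if $n$ is odd, and it is affine with slope $u_{n+1}$ if $n$ is even.

Let $\mathcal L_n$ be the set of the affine functions $\ell=\sum_{j<n}(\omega_j-\omega'_j)a_j$ on $I_n$. Their slopes lie in $u_n\ZZ$. They form at most $(2N)^{n/2}$ classes modulo constants in $y_n\ZZ$, since the class is determined by the even digits. The slope vanishes only when these digits agree, and then $\ell\in y_n\ZZ$.

\begin{lem}
If $c$ is small, the $a_n$ can be chosen so that $|\ddot a_n|\le C(2/N)^{n/2}$ and
\begin{equation}\label{sep}
\ddot a_n(t)\ne0\ \Longrightarrow\ |\ell(t)+ia_n(t)|\ge\eta_n\quad\text{for all }\ell\in\mathcal L_n,\ 0<|i|<N_n.
\end{equation}
\end{lem}

\begin{proof}
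Suppose that $a_1,\dots,a_{n-1}$ are known. We shall ensure that on $I_n$
\begin{equation}\label{range}
\eta_n\le a_n\le\frac{y_n}{N_n-1/2},\qquad|\dot a_n|\le\frac{u_n}{N_n-1/2}.
\end{equation}
This gives \eqref{sep} for constant $\ell$, because $\eta_n\le y_n/(4N)$.

Let $\Delta(t,a)$ be the minimum of $|\ell(t)+ia|$ over nonconstant $\ell\in\mathcal L_n$ and $0<|i|<N_n$, with $\Delta=\infty$ if there is no such $\ell$. Define the Lipschitz function $\phi=\min\{1,(\Delta/\eta_n-1)_+\}$. Consider a curve $a$ satisfying the velocity bound in \eqref{range}. Each $\ell+ia$ is then monotone, with speed between $|\dot\ell|/(4N)$ and $2|\dot\ell|$. It comes within $2\eta_n$ of at most $C|\dot\ell||I_n|/y_n$ points of $y_n\ZZ$, and it stays near each for a time at most $C\eta_n/|\dot\ell|$. Summing over $i$ and over the classes,
\begin{equation}\label{off}
|\{t\in I_n:\phi(t,a(t))\ne1\}|\le C(2N)^{n/2}\,\frac{\eta_n}{y_n}\,|I_n|\le Cc\,|I_n|.
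\end{equation}

Now measure lengths in units of $y_n$ and velocities in units of $u_n$, so that $I_n$ becomes $[0,2]$ or $[0,1]$. For each parity fix a smooth model $\bar a$ starting at rest from $0$, with $0\le\bar a,\dot{\bar a}\le1/N_n$. We ask that $\ddot{\bar a}$ vanish near the endpoints, and that it be nonnegative and not identically zero on the first half. The model ends at rest at $1/N_n$ if $n$ is odd, and with velocity $1/N_n$ if $n$ is even. Fix also two smooth accelerations $h_1,h_2$, supported inside the second half, which change the final position and velocity by $(1,0)$ and $(0,1)$. For $|\lambda|\le\sqrt c$, solve
\[
\ddot a=(\ddot{\bar a}+\lambda_1h_1+\lambda_2h_2)\,\phi(t,a),\qquad a(0)=\eta_n/y_n,\quad\dot a(0)=0.
\]
As long as the velocity bound holds, \eqref{off} shows that $a$ is within $C\sqrt c$ of $\bar a$ in $C^1$. So the upper bounds in \eqref{range} hold throughout. The lower bound follows from convexity on the first half, and from the closeness to $\bar a$ on the second.

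By \eqref{off} again, the final state of $a$ differs from that of $\bar a$ by $\lambda+O(c)$. It depends continuously on $\lambda$, so Brouwer's theorem gives a $\lambda$ for which the two states coincide. In the original units, $|\ddot a_n|\le Cu_n^2/y_n\le C(2/N)^{n/2}$.
\end{proof}

In $\RR^d$ we use all the curves $\gamma=(\gamma_{\omega^1},\dots,\gamma_{\omega^d})$. For $t\in I_n$ and $\mathbf i\in\{0,\dots,N_n-1\}^d$, let $\mathcal C^{\mathbf i}_t$ be the set of the positions $\gamma(t)$ whose $n$-th digits form the vector $\mathbf i$. The digits of rank $j>n$ contribute between $0$ and $\eta_n/2$ to each coordinate. So by \eqref{sep} these sets are $\eta_n/2$ apart whenever $\ddot a_n(t)\ne0$. Define
\[
F(t,x)=\ddot a_n(t)\sum_{\mathbf i}\mathbf i\,\Big(1-\frac{2}{\eta_n}\dist(x,\mathcal C_t^{\mathbf i})\Big)_+\quad(t\in I_n),\qquad F(T,\cdot)=0.
\]
This force is continuous and compactly supported, and every $\gamma$ solves $\ddot\gamma=F(t,\gamma)$.

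For $t\in I_n$ we have $|F|+\eta_n|\nabla F|\le C(2/N)^{n/2}$, and the support of $F(t,\cdot)$ has measure at most $C((2N)^n\eta_n)^d$. Interpolation between $L^p$ and $W^{1,p}$ gives
\[
\|F(t,\cdot)\|_{W^{s,p}}\le C\Big((2/N)^{1/2}\,\theta^s\,(2N/\theta)^{d/p}\Big)^n.
\]
If $s<1/2$, this is bounded for $\theta=8N$ and $N$ large. If $s<d/p$, it is bounded for $N=3$ and $\theta$ large.

The even digits give to $\dot\gamma_\omega(T)$ any value in $[0,1]$. Once they are fixed, the odd digits move $\gamma_\omega(T)$ over an interval of length $1$. So the compact set $S$ of final states has measure at least $1$, whereas $\dot\gamma(0)=0$ for every $\gamma$.

Reverse time, and the velocities in $S$ accordingly. From each point of $S$ there is now a solution ending in the null set $\{v=0\}$. The data with a unique solution form a Borel set, because the diameter of the set of solutions is upper semicontinuous. By Lemma~\ref{compress}, they form a null subset of $S$. Hence almost every point of $S$ has at least two solutions.

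\section{Control of $[G]_2$: proof of Prop.~\ref{key}}\label{control}

We fix an $(r,M)$-regular family with $m(\Omega)>0$. Unless stated otherwise, constants depend only on $d$ and $M$. The scales $\delta,w,h$ and the ratios $H,D$ are dyadic.

The oscillation of $g$ can be exploited on sets of labels that have bounded density on small boxes. We first show that most labels belong to such sets.

\subsection{Sparse sets of labels}

A set $L\subset\Omega$ is \emph{$(\delta,w,K)$-sparse at time $t$} if
\[
m\{z\in L:(Y_t,V_t)(z)\in Q\}\le K|Q|\quad\text{for every $(\delta,w)$-box $Q$}.
\]
It is then also $(\delta,h,K)$-sparse for $h\ge w$. For a measurable $\mathcal B\subset[0,1)\times\Omega$, we denote its sections by $\mathcal B_t$ and its $dt\otimes m$ measure by $|\mathcal B|$. Define
\[
\Theta(\delta,w,K)=\inf\Big\{\frac{|\mathcal B|}{m(\Omega)}:\ \Omega\setminus\mathcal B_t\text{ is $(\delta,w,K)$-sparse at each time }t\Big\}.
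\]
For $\delta\le r\le w$ we put
\[
A=\delta w/r^2,\qquad\Lambda=w/\delta.
\]
Covering a $(\delta,w)$-box by $(r,r)$-boxes, we get from (H1)
\begin{equation}\label{trivial}
\Theta(\delta,w,K)=0\quad\text{if }K\ge2^dM(r/\delta)^d.
\end{equation}
We shall prove the following much better bound.

\begin{prop}\label{tail}
For every $\eps>0$ there is $C_\eps$ such that, for $\delta\le r\le w$,
\[
\Theta(\delta,w,C_\eps\Lambda^\eps)\le C_\eps\Lambda^\eps/A.
\]
\end{prop}

We call a label \emph{$\delta$-straight on $J$} if $r\omega_z(J)\le\delta$. It is then $\delta$-straight on every subinterval. If $J$ runs over a partition of $[0,1)$ into intervals of length $\ell$, superadditivity gives
\begin{equation}\label{straight}
\sum_J|J|\,m\{z\text{ is not $\delta$-straight on }J\}\le M\ell\,(r/\delta)^2\,m(\Omega).
\end{equation}

\begin{lem}\label{persist}
Let $4\sqrt d\,\delta\le r\le w$ and $|I|\le4\delta/w$, and let the labels of $L$ be $\delta$-straight on $I$. If two of them share a $(\delta,w)$-box at some time of $I$, then $|y|\le C\delta$ and $|u|\le Cw$ on $I$. If $L$ is $(\delta,w,K)$-sparse at some time of $I$, then it is $(\delta,w,CK)$-sparse at all times of $I$.
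\end{lem}

\begin{proof}
Condition (H2) applies, and gives $|u|\le(\sqrt d+1)w$ and $|y|\le(5\sqrt d+2)\delta$. So the labels that are in one box at one time are in a bounded number of boxes at any other time.
\end{proof}

\subsection{A recursive inequality for $\Theta$}

A label that visits crowded boxes does so either for a very short time or at well separated times. The first case has little weight. In the second, two visits determine the velocity accurately.

\begin{lem}\label{rec}
There is $C_1\ge1$ with the following property. Let $2\le H\le D$ and $4\sqrt d\,D\delta\le r\le w/D$. Assume that the positive numbers $K$ and $K_h^\pm$, $H\le h\le D$, satisfy
\[
C_1\log_2D\ \sqrt{K_h^+K_h^-}\le K.
\]
Then
\begin{multline*}
\Theta(\delta,w,K)\le C_1\Big(\frac DA+\frac HD\,\Theta\big(\delta,w/D,K/C_1\big)\\
+\sum_{H\le h\le D}\big(\Theta(h\delta,w,K_h^+)+\Theta(\delta,w/h,K_h^-)\big)\Big).
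\end{multline*}
\end{lem}

\begin{proof}
Let $\mathcal B^0$ and $\mathcal B^{h,\pm}$ be admissible sets for the $\Theta$'s on the right, and let $\mathcal B^h=\mathcal B^{h,+}\cup\mathcal B^{h,-}$. Put $\tau=\delta/w$ and cut $[0,1)$ into intervals $J$ of length $D\tau$. On each $J$ we discard the labels that are not $\delta$-straight. By \eqref{straight} this costs at most $MD\,m(\Omega)/A$. Fix $J$, and let $S$ be the set of the remaining labels.

\medskip\noindent\emph{The crowded set.}
Choose $t_J\in J$ at which $m(\mathcal B^0_t)$ is at most its mean over $J$, and put $P=S\cap\mathcal B^0_{t_J}$. By Lemma~\ref{persist} at the scales $(\delta,w/D)$, the set $S\setminus P$ is $(\delta,w,K/2)$-sparse throughout $J$ if $C_1$ is large.

Let $K'=K/(2\cdot4^d)$. Let $\mathcal Q_t$ be the family of grid $(\delta,w)$-boxes $Q$ in which $P$ has mass greater than $K'|Q|$ at time $t$. Put
\[
E=\Big\{(t,z)\in J\times P:\ (Y_t,V_t)(z)\in\bigcup\mathcal Q_t\Big\}.
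\]
A box meets at most $4^d$ grid boxes, so $S\setminus E_t$ is $(\delta,w,K)$-sparse at time $t$. It remains to bound $|E|$. Note that
\begin{equation}\label{count}
K'(\delta w)^d\,\#\mathcal Q_t\le m(E_t).
\end{equation}

\medskip\noindent\emph{Separated times.}
Call $(I,I')$ a Whitney pair if $I<I'$ are dyadic subintervals of $J$ of equal length, separated by a gap of length $|I|$ or $2|I|$. Any two times $t<t'$ of $J$ belong to a Whitney pair with $|I|\ge(t'-t)/4$. Indeed, take the largest scale at which their dyadic intervals are neither equal nor adjacent. Each interval belongs to at most four pairs.

Let $E^z=\{t:(t,z)\in E\}$. We claim that
\begin{equation}\label{whitney}
|E^z|\le8H\tau+2\sum_{(I,I'):\,|I|\ge H\tau}\min\big\{|E^z\cap I|,\,|E^z\cap I'|\big\}.
\end{equation}
To see this, assume $|E^z|\ge8H\tau$. Match the first half of $E^z$ with the second half by the increasing measure preserving map. Matched times are at least $|E^z|/2\ge4H\tau$ apart, so they lie in one of the pairs in the sum. The times of $I$ that are matched into $I'$ have measure at most the minimum written. This proves \eqref{whitney}.

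\medskip\noindent\emph{One Whitney pair.}
Fix a pair with $|I|=h\tau$. Its convex hull has length at most $4h\tau$, so Lemma~\ref{persist} applies on it at the scales $(h\delta,w)$ and $(\delta,w/h)$. Choose $t_0\in I$ at which $m(\mathcal B^h_t)$ is at most its mean over $I$, and put $L=P\setminus\mathcal B^h_{t_0}$. The integral over $P\setminus L$ of the minimum in \eqref{whitney} is at most $\int_Im(\mathcal B^h_t)\,dt$.

Split $L$ into sets $L_U$ according to the grid $(h\delta,w)$-box $U$ occupied at time $t_0$. Then
\begin{equation}\label{big}
m(L_U)\le K_h^+h^d(\delta w)^d.
\end{equation}
Let $n_U(t)$ be the number of boxes of $\mathcal Q_t$ that contain a label of $L_U$ at time $t$. By Lemma~\ref{persist}, each box is counted by a bounded number of $U$'s. So $\sum_Un_U(t)\le C\#\mathcal Q_t$ on $I\cup I'$.

Suppose that two labels share a $(\delta,w)$-box at $t\in I$ and another at $t'\in I'$. By (H2), $|t'-t||u_t|\le C\delta$, and hence $|u_t|\le Cw/h$. Now $L$ is $(\delta,w/h,CK_h^-)$-sparse at time $t$. So the labels of $L$ that visit two given boxes at the times $t$ and $t'$ have mass at most $CK_h^-h^{-d}(\delta w)^d$. Therefore
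\[
\int_{L_U}|E^z\cap I|\,|E^z\cap I'|\,dm\le CK_h^-h^{-d}(\delta w)^d\Big(\int_{I\cup I'}n_U\,dt\Big)^2.
\]
We bound the minimum by the geometric mean, apply the Cauchy--Schwarz inequality with \eqref{big}, and sum over $U$. By \eqref{count},
\[
\int_L\min\big\{|E^z\cap I|,|E^z\cap I'|\big\}\,dm\le C\,\frac{\sqrt{K_h^+K_h^-}}{K}\int_{I\cup I'}m(E_t)\,dt.
\]

\medskip\noindent\emph{Summation.}
There are at most $\log_2D$ values of $h$. Integrating \eqref{whitney} over $P$, we get
\[
|E|\le\frac{8H}D\int_Jm(\mathcal B^0_t)\,dt+C\sum_h\int_Jm(\mathcal B^h_t)\,dt+\frac C{C_1}|E|.
\]
The last term is absorbed if $C_1$ is large. Summing over $J$ ends the proof.
\end{proof}

\subsection{Upper bound for $\Theta$: proof of Prop.~\ref{tail}}

Fix an integer $n\ge2/\eps$ and let $D=H^n$. Take $H$ so large that
\begin{equation}\label{H}
C_1\big(HD^{-\eps}+2H^{-\eps}\log_2D\big)\le1/2.
\end{equation}
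For $\mu>0$ define
\[
K(\delta,w;\mu)=C_2\,\Lambda^\eps\,2^{(\log_D(A/\mu))^2}.
\]
The Gaussian factor varies slowly enough to fit Lemma~\ref{rec}, and it grows fast enough to reach the trivial bound \eqref{trivial}. We prove by induction on the dyadic number $\Lambda\ge1$ that, for all $\mu>0$,
\begin{equation}\label{claim}
\Theta\big(\delta,w,K(\delta,w;\mu)\big)\le C_3\Lambda^\eps/\mu,\qquad C_3=2C_1D.
\end{equation}
The case $\mu=A$ is Prop.~\ref{tail}.

We may assume $\mu>1$, because $\Theta\le1$. Write $K=K(\delta,w;\mu)$. For every $a\ge0$ there is $c>0$, depending on $a$ and $D$, such that $K\ge c\,C_2(\mu/A)^a$. So, if $C_2$ is large, \eqref{trivial} shows that the left side of \eqref{claim} vanishes in three cases:
\begin{itemize}
\item $r<4\sqrt d\,D\delta$. Then $r/\delta$ is bounded, and we take $a=0$.
\item $w<Dr$. Then $r/\delta=w/(rA)\le D\mu/A$, and we take $a=d$.
\item $\mu/A\ge\Lambda^\eps$. Then $r/\delta\le\Lambda\le(\mu/A)^{1/\eps}$, and we take $a=d/\eps$.
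\end{itemize}
These include the case $\Lambda=1$.

In the remaining case we apply Lemma~\ref{rec} with $K_h^+=K(h\delta,w;\mu)$ and $K_h^-=K(\delta,w/h;\mu)$. This is allowed by \eqref{H}, since
\[
\sqrt{K_h^+K_h^-}=h^{-\eps}\,2^{(\log_Dh)^2}K\le2H^{-\eps}K.
\]
Moreover $K(\delta,w/D;\mu/D)=D^{-\eps}K\le K/C_1$. Thus the induction hypothesis bounds every $\Theta$ on the right side of the lemma. As $1/A\le\Lambda^\eps/\mu$, we obtain
\[
\Theta(\delta,w,K)\le C_1\big(D+C_3HD^{-\eps}+2C_3H^{-\eps}\log_2D\big)\frac{\Lambda^\eps}\mu\le C_3\frac{\Lambda^\eps}\mu.
\]
This proves \eqref{claim}.

\subsection{Averaging on a sparse set}

Let $\Gamma$ be an even real Schwartz function such that $\hat\Gamma=1$ on $\{1/16\le|k|\le2\}$ and $\hat\Gamma=0$ outside $\{1/32\le|k|\le4\}$. Then $g=\Gamma_\delta*g$.

\begin{lem}\label{aver}
For every $\eps>0$ there is $C_\eps$, depending also on $\kappa$, with the following property. Let $\delta\le\min\{r^{1+\kappa},r/C_\eps\}$, $r\le w\le1$ and $|J|=\delta/w$. Assume that the labels of $L$ are $\delta$-straight on $J$, and that $L$ is $(\delta,w,K)$-sparse at all times of $J$. Let $\sigma:L\to[-1,1]$ be measurable, and let $\varrho_t$ be the image of $\sigma m$ under $Y_t$. Then
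\[
\int_J\|\Gamma_\delta*\varrho_t\|_{L^2}^2\,dt\le C_\eps w^{-\eps}\,\mathcal T,\qquad\mathcal T=K\int_L\Big(w|J|\sigma^2+\frac{r^2}\delta\,\omega_z(J)^2\Big)dm.
\]
\end{lem}

\begin{proof}
Define $\chi$ by $\hat\chi(l)=(1+|l|^2)^{-d-1}$, and put $\phi(x,v)=\Gamma(x)\chi(v)$. Both $\phi$ and $\nabla\phi$ are continuous and rapidly decreasing. For a signed measure $\nu$ on $\RR^{2d}$ let
\[
\mathcal E_h(\nu)=\|(\Gamma_\delta\otimes\chi_h)*\nu\|_{L^2}^2=c_d\iint\hat\Gamma(\delta k)^2\,\hat\chi(hl)^2\,|\hat\nu(k,l)|^2\,dk\,dl.
\]
Let $\nu_t$ be the image of $\sigma m$ under $(Y_t,V_t)$. Take an even $\vartheta\in C_c^\infty$ equal to $1$ on $B_M$. Then $\hat\varrho_t(k)$ is a constant multiple of $\int\hat\nu_t(k,l)\hat\vartheta(l)\,dl$, and $\hat\vartheta/\hat\chi\in L^2$. Hence
\begin{equation}\label{start}
\|\Gamma_\delta*\varrho_t\|_{L^2}^2\le C\mathcal E_1(\nu_t).
\end{equation}
We lower $h$ from $1$ to $w$ by steps of a large ratio $D$. Constants that depend on $D$ or $\kappa$ are written $C_D$. Let $Dw\le h\le1$, let $I\subset J$ have length $D\delta/h$, and let $t_0\in I$.

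\medskip\noindent\emph{Free transport.}
Let $\nu'_t$ be the image of $\nu_{t_0}$ under $(x,v)\mapsto(x+(t-t_0)v,v)$. Thus $\hat\nu'_t(k,l)=\hat\nu_{t_0}(k,l+(t-t_0)k)$. For $1/32\le|k|\le4$ we have
\[
\int_{-D}^D\hat\chi(l-ak)^2\,da\le C\,\hat\chi(l/D)^2.
\]
Indeed the left side is always bounded, and it is at most $CD|l|^{-4d-4}$ when $|l|\ge8D$. It follows that
\begin{equation}\label{free}
\frac1{|I|}\int_I\mathcal E_h(\nu'_t)\,dt\le\frac CD\,\mathcal E_{h/D}(\nu_{t_0}).
\end{equation}

\medskip\noindent\emph{Comparison with the true motion.}
Fix $t\in I$ and put
\[
\eta(z)=Dr/h+r\omega_z(I)/\delta\in[r,2].
\]
We claim that
\begin{equation}\label{compare}
\mathcal E_h(\nu_t)\le C\,\mathcal E_h(\nu'_t)+C_DK\int_L\sigma^2\eta^2\,dm.
\end{equation}
Use the coordinates $\zeta=(x/\delta,v/h)$. Let $P(z)$ be the true state of $z$ at time $t$, let $P'(z)$ be its freely transported state, and let $e=P-P'$. Put $R=r/(4D\delta)$, which is as large as we wish if $C_\eps$ is large. We apply (H2), starting from $t$ or from $t_0$, and find
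\begin{equation}\label{rigid}
|e(z)-e(z')|\le\eta(z)+\eta(z')\le4
\end{equation}
whenever $|P(z)-P(z')|\le R$ or $|P'(z)-P'(z')|\le R$.

In particular $P'$, like $P$, puts a mass at most $CK(\delta h)^d$ in each unit cube. Let $\psi(\zeta)=(1+|\zeta|)^{-2d-1}$. By the Cauchy--Schwarz inequality, for any function $a$ on $L$,
\begin{equation}\label{schur}
(\delta h)^{-d}\int\Big(\int_L|a|\,\psi(\zeta-P)\,dm\Big)^2d\zeta\le CK\int_La^2\,dm,
\end{equation}
and the same holds with $P'$.

Tile $\RR^{2d}$ by cubes $U$ of diameter $R/4$. Let $L_U=\{z\in L:\dist(P(z),U)\le R/4\}$. If this set is not empty, choose $z_U\in L_U$ with $\eta(z_U)\le2\inf_{L_U}\eta$, and put $e_U=e(z_U)$. Three facts follow from \eqref{rigid}.
\begin{itemize}
\item On $L_U$ we have $|e-e_U|\le3\eta$.
\item Outside $L_U$ we have $\dist(P'+e_U,U)\ge R/8$. Otherwise $|P'(z)-P'(z_U)|\le R$, and then $\dist(P(z),U)\le R/8+4\le R/4$.
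\item The cubes $U-e_U$ overlap at most $3^{2d}$ times. Indeed, if $U-e_U$ meets $\tilde U-e_{\tilde U}$, then $|P'(z_U)-P'(z_{\tilde U})|\le R$. So $|e_U-e_{\tilde U}|\le4$, and $U$ touches $\tilde U$.
\end{itemize}
For $N\ge1/\kappa$ we have $R^{-N}\le C_Dr\le C_D\eta$. Using the decay of $\nabla\phi$ on $L_U$ and that of $\phi$ outside $L_U$, we get for $\zeta\in U$
\begin{multline*}
\Big|\int_L\sigma\,\phi(\zeta-P)\,dm\Big|\le\Big|\int_L\sigma\,\phi(\zeta-e_U-P')\,dm\Big|\\
+C_D\int_L|\sigma|\,\eta\,\big(\psi(\zeta-P)+\psi(\zeta-e_U-P')\big)\,dm.
\end{multline*}
If $L_U$ is empty, this holds without the terms containing $P'$. We square, integrate over $U$, sum over the cubes and use \eqref{schur}. This gives \eqref{compare}.

\medskip\noindent\emph{Iteration.}
Put $S_h=h\int_J\mathcal E_h(\nu_t)\,dt$. Combine \eqref{compare} with \eqref{free}, average over $t_0\in I$, and sum over a partition of $J$ into such intervals $I$. Since $r^2/h\le w$ and $\omega_z^2$ is superadditive,
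\[
h\sum_I|I|\,\sigma^2\eta^2\le C_D\Big(w|J|\sigma^2+\frac{r^2}\delta\,\omega_z(J)^2\Big).
\]
Hence $S_h\le C_4S_{h/D}+C_D\mathcal T$, where $C_4\ge2$ does not depend on $D$. After $n\le\log_D(1/w)$ steps we reach $h\in[w,Dw)$, and there \eqref{schur} gives $S_h\le C_D\mathcal T$. So $S_1\le C_DC_4^n\mathcal T$. We choose $D$ with $D^\eps\ge C_4$ and conclude by \eqref{start}.
\end{proof}

\subsection{Conclusion}

Constants now depend on $\eps$ and $\kappa$ as well. Suppose that $Y_t$ sends a mass at most $K\delta^d$ of a set $L$ into each cube of side $\delta$. Since $|g|^{2d}\le C|\Gamma_\delta|*|g|^{2d}$,
\begin{equation}\label{Lp}
\int_L|g(t,Y_t)|^{2d}\,dm\le CK\|g(t,\cdot)\|_{L^{2d}}^{2d}.
\end{equation}
By (H1) we may take $L=\Omega$ and $K=C\delta^{-d}$. H\"older's inequality then gives the bound on $[G]_1$.

If $r/\delta$ is bounded, then $r$ is bounded from below, because $\delta\le r^{1+\kappa}$. The bound on $[G]_2$ then follows from that on $[G]_1$. So we assume that $r/\delta$ is large.

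By duality,
\[
[G(z)]_2\le2\int_0^1\sigma(t,z)\,g(t,Y_t(z))\,dt,
\]
where $\sigma(\cdot,z)$ is a step function whose successive values satisfy $\sum_i\sigma_i^2\le1$. We take rational steps and values, so that $\sigma$ can be chosen measurable.

Let $w_0$ be the smallest dyadic number with $w_0\ge r^2/\delta$, and let $w_*=1/\delta$. Then $\delta\le r\le w_0\le w_*$. For $w_0\le w<w_*$ we have $\Lambda\le\delta^{-2}$ and $A\ge w/w_0$. Take an exceptional set given by Prop.~\ref{tail} with exponent $\eps/2$. In each dyadic interval $J$ of length $\delta/w$, choose a time at which its section has at most the mean mass. Remove this section, and also the labels that are not $\delta$-straight on $J$. By Lemma~\ref{persist} and \eqref{straight}, the remaining set $L_J$ is $(\delta,w,C\delta^{-\eps})$-sparse throughout $J$, and
\begin{equation}\label{LJ}
\sum_{|J|=\delta/w}|J|\,m(\Omega\setminus L_J)\le C\delta^{-\eps}\,\frac{w_0}w\,m(\Omega).
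\end{equation}
For $w=w_*$ the boxes have volume $1$, so $\Omega$ itself is $(\delta,w_*,C)$-sparse by (H1).

Assign each $(t,z)$ to the smallest $w\in[w_0,w_*)$ for which the dyadic interval $J\ni t$ of length $\delta/w$ satisfies
\[
z\in L_J\quad\text{and}\quad\sigma(\cdot,z)\text{ is constant on }J.
\]
If there is none, assign it to $w_*$. This splits $\sigma$ as $\sum_w\sigma_w$. The intervals are nested, so for $w<w_*$ the function $\sigma_w(\cdot,z)$ is constant on each $J$ of length $\delta/w$. We claim that
\begin{equation}\label{mass}
\iint\sigma_w^2\,dt\,dm\le C\delta^{-\eps}\,\frac{w_0}w\,m(\Omega).
\end{equation}
This is clear for $w=w_0$. For $w>w_0$, one of the two conditions has failed at level $w/2$. The first failure is controlled by \eqref{LJ}. As for the second, each step of $\sigma(\cdot,z)$ meets at most two intervals on which this function is not constant. These contribute at most $4(\delta/w)\sum_i\sigma_i^2\le4w_0/w$ for each $z$.

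If $w\le1$, we apply Lemma~\ref{aver} on each $J$ and sum. By \eqref{mass} and $\sum_J\omega_z(J)^2\le M$,
\[
\Big|\iint\sigma_w\,g(t,Y_t)\,dt\,dm\Big|\le C\delta^{-2\eps}\,w_0^{1/2}\,m(\Omega)^{1/2}\|g\|_{L^2}.
\]

If $w>1$, we use that the velocities are bounded. The support of $\sigma_w(t,\cdot)$ then satisfies \eqref{Lp} with $K=C\delta^{-\eps}w^d$. By H\"older's inequality and \eqref{mass},
\begin{align*}
\Big|\iint\sigma_w\,g(t,Y_t)\,dt\,dm\Big|&\le C\,m(\Omega)^{\frac12-\frac1{2d}}\,\|\sigma_w\|_{L^2}\,(\delta^{-\eps}w^d)^{\frac1{2d}}\,\|g\|_{L^{2d}}\\
&\le C\delta^{-\eps}\,w_0^{1/2}\,m(\Omega)^{1-\frac1{2d}}\|g\|_{L^{2d}}.
\end{align*}

There are at most $C\log(1/\delta)$ values of $w$, and $w_0^{1/2}\le2r\delta^{-1/2}$. Therefore
\[
\int_\Omega[G]_2\,dm\le C\,r\,\delta^{-1/2-3\eps}\|g\|_m.
\]
Since $\eps$ is arbitrary, Prop.~\ref{key} is proved.

\end{document}
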